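\documentclass[12pt, a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym,theorem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\newcommand{\M}[1]{\mathcal{#1}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\de}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\Hm}{\mathcal{H}^{n-1}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Everywhere discontinuous half-harmonic maps into the circle}
\author{Claude}
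\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given a bounded open set $\Omega\subset\R^n$, $n\ge2$, and any non-constant exterior datum of finite energy, we show that there are infinitely many weakly half-harmonic maps into $\sph^1$ which are discontinuous at every point of $\Omega$. This is the fractional counterpart of a theorem of Rivi\`ere, and it confirms a prediction of Millot, Pegon and Schikorra. In dimension $2$ we prescribe the singular set arbitrarily, up to countably many points, and on a ball we find everywhere discontinuous solutions even for a constant datum. The proofs combine a relaxed energy for liftings, a strict inequality of Brezis-Coron type and Baire's theorem. We also construct everywhere discontinuous $s$-harmonic maps for every $s\in(\frac12,1)$, which answers a question of the same authors.
\end{abstract}

\section{Introduction}

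Half-harmonic maps were introduced by Da Lio and Rivi\`ere \cite{DLR,DLR2}, who proved that in dimension one every weak solution is smooth. In dimension $n\ge 2$ the equation is supercritical, and partial regularity has been obtained under additional hypotheses, such as stationarity or minimality. In this paper we show that the equation alone gives no regularity at all, already when the target is the circle $\sph^1\subset\mathbb{C}$.

Let $\Omega\subset\R^n$, $n\ge2$, be a non-empty bounded open set. For a measurable map $u:\R^n\to\mathbb{C}$ we consider, as in \cite{milsir}, the energy
\begin{equation}\label{energy}
E(u):=\frac{\gamma_n}{2}\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(\xi)|^2}{|x-\xi|^{n+1}}\,dxd\xi,\qquad \gamma_n:=\pi^{-\frac{n+1}{2}}\Gamma\left(\tfrac{n+1}{2}\right).
\end{equation}
It equals $\|(-\Delta)^\frac14u\|_{L^2}^2$ when $u$ vanishes outside $\Omega$. Given $g:\R^n\to\sph^1$ with $E(g)<\infty$, set
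$$\M{E}_g:=\left\{u:\R^n\to\sph^1\ :\ E(u)<\infty,\ u=g\text{ a.e. in }\R^n\setminus\Omega\right\}.$$
A map $u\in\M{E}_g$ is \emph{weakly half-harmonic} if it solves the Euler-Lagrange equation of $E$, namely
\begin{equation}\label{EL}
(-\Delta)^\frac12u=\lambda_u u\quad\text{in }\M{D}'(\Omega),\qquad \lambda_u(x):=\frac{\gamma_n}{2}\int_{\R^n}\frac{|u(x)-u(\xi)|^2}{|x-\xi|^{n+1}}\,d\xi.
\end{equation}
It is \emph{stationary} in an open set $O\subset\Omega$ if $\frac{d}{dt}E(u\circ\Phi_t)|_{t=0}=0$ for the flow $\Phi_t$ of every vector field in $C^\infty_c(O,\R^n)$. Replacing the exponent $n+1$ by $n+2s$, $0<s<1$, and adjusting the constant, one defines in the same way the energy $E_s$ and the weakly $s$-harmonic maps. We write $\sing(u)$ for the set of points of $\Omega$ having no neighborhood in which $u$ is continuous.

The following regularity theorem is contained in \cite[Thms. 1.2 and 1.3]{MPS}. For $s=\frac12$ it goes back to \cite{milsir} and rests on the theory of harmonic maps with free boundary, see also \cite{HL,Moser,Scheven}.

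\begin{thmx}[Millot-Sire \cite{milsir}, Millot-Pegon-Schikorra \cite{MPS}]\label{thmreg}
Let $s\in[\frac12,1)$ and let $u$ be a weakly $s$-harmonic map into a sphere, stationary in $\Omega$. Then $u$ is smooth in $\Omega\setminus\sing(u)$ and $\Hm(\sing(u))=0$. If $s>\frac12$, or if $u$ is a minimizer, then $\sing(u)$ has Hausdorff dimension at most $n-2$, and is locally finite when $n=2$.
\end{thmx}

For classical harmonic maps it is known that a hypothesis such as stationarity cannot be dropped.

\begin{thmx}[Rivi\`ere \cite{Riv}]\label{thmRiv}
Every smooth non-constant map $\de B^3\to\sph^2$ is the trace of a weakly harmonic map in $H^1(B^3,\sph^2)$ which is discontinuous everywhere.
\end{thmx}

Millot, Pegon and Schikorra \cite[Remark 1.4]{MPS} predicted that there should likewise be an everywhere discontinuous half-harmonic map from the $2$-dimensional disk into $\sph^1$, see also \cite{milpeg}. Possible applications to the regularity theory in dimension $2$ are also mentioned by Hyder and Martinazzi \cite{HM} in their study of the degree of one-dimensional half-harmonic maps. Our first result confirms the prediction, in every dimension, on every domain and for every non-constant datum.

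\begin{thm}\label{mainthm}
Assume that $g$ is not a.e. constant in $\R^n\setminus\Omega$. Then there are infinitely many weakly half-harmonic maps $u\in\M{E}_g$ such that
\begin{equation}\label{wild}
\text{the essential range of }u|_B\text{ is all of }\sph^1\text{ for every ball }B\subset\Omega.
\end{equation}
In particular they are discontinuous at every point of $\Omega$. Their energy can be taken arbitrarily close to $\min_{\M{E}_g}E$.
\end{thm}

Since $(-\Delta)^\frac12u$ is parallel to $u$, these maps are also weakly half-harmonic into any submanifold of $\R^N$ which contains $\sph^1$ as a geodesic, for instance into any sphere. Their Poisson extensions are weakly harmonic maps with free boundary which are singular along the whole free boundary.

As in \cite{Riv}, the solutions will be minimizers of a relaxed energy of the type introduced by Bethuel, Brezis and Coron \cite{BBC}. For $H^\frac12$-maps into $\sph^1$ such energies were studied in \cite{BBM2,GMS,milpis}, and the use of \cite{milpis} was suggested in \cite{MPS}. We find it convenient to work with liftings instead of minimal connections. If $w$ belongs to $H^\frac12_{\loc}$, then $j(w):=\im(\bar w\nabla w)$ is a well defined distribution, see Section \ref{s:phases}. Let $\M{M}$ be the Banach space of finite $\R^n$-valued Borel measures on $\R^n$, with the total variation norm $\|\cdot\|$, and define the space of \emph{phases}
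$$\M{X}:=\left\{\phi\in L^1(\R^n,\R)\ :\ \phi=0\text{ in }\R^n\setminus\Omega,\ \ E(e^{i\phi})<\infty,\ \ \mu_\phi:=\nabla\phi-j(e^{i\phi})\in\M{M}\right\}.$$
The measure $\mu_\phi$ records the jumps of $\phi$ by multiples of $2\pi$, which are invisible in $e^{i\phi}$. We fix once and for all a minimizer $u_0$ of $E$ in $\M{E}_g$, and for $S\in\M{M}$ we set
$$u_\phi:=u_0e^{i\phi}\in\M{E}_g,\qquad F_S(\phi):=E(u_\phi)+\|\mu_\phi-S\|,\qquad\phi\in\M{X}.$$
Theorem \ref{mainthm} is a consequence of the fact that total discontinuity is generic.

\begin{thm}\label{mainthm2}
For every $S\in\M{M}$ the functional $F_S$ has a minimizer in $\M{X}$. For every minimizer $\phi$, the map $u_\phi$ is weakly half-harmonic and $E(u_\phi)\le E(u_0)+\|S\|$. If $g$ is not a.e. constant in $\R^n\setminus\Omega$, then for $S$ in a dense $G_\delta$ subset of $\M{M}$ all these maps satisfy \eqref{wild}.
\end{thm}

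The geometric idea is the following. We call $\mu_\phi-S$ the \emph{wall} of $\phi$. A piece of wall with density $2\pi$ and normal $\nu$ can be traded for a thin layer across which $u=u_\phi$ turns once around $\sph^1$. To leading order the two have the same cost, and the next term favors the layer whenever $j(u)\cdot\nu<\lambda_u$ (Lemma \ref{strictestimate}). This is a higher-dimensional form of the strict inequalities in \cite[Lemma 2]{bc} and \cite[Lemma 4.1]{HM}. It follows that near a regular point of $u$ all the normals of the wall lie in a narrow enough cone to make the phase essentially monotone in an open set of directions. We exhibit one explicit measure, of arbitrarily small mass, which is incompatible with this monotonicity (Lemma \ref{l:force}), and Baire's theorem concludes the proof. In contrast with the inductive insertion of dipoles in \cite{Riv}, we never have to identify a minimizer or follow its singularities from one step to the next.

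\medskip

The method also allows us to decide where the singularities are.

\begin{thm}\label{thmK}
Let $n=2$, assume that $g$ is not a.e. constant in $\R^2\setminus\Omega$, and let $K$ be any relatively closed subset of $\Omega$. Then there is a weakly half-harmonic map $u\in\M{E}_g$ such that $K\subset\sing(u)$ and $\sing(u)\setminus K$ is at most countable.
\end{thm}

Thus, for one and the same datum, there are solutions whose singular sets have any given Hausdorff dimension in $[0,2]$. We do not know whether one can achieve $\sing(u)=K$ for every $K$ without isolated points.

\medskip

Next we consider constant data. On an interval, a half-harmonic map with constant exterior datum is constant by \cite[Thm. 1.4]{HM}, while this can fail on a union of two intervals \cite{HM2}. On a ball of higher dimension it fails in the strongest way.

\begin{thm}\label{thmconst}
Let $\Omega$ be a ball in $\R^n$, $n\ge2$, and $g\equiv1$. Then there is a weakly half-harmonic map $u\in\M{E}_g$ satisfying \eqref{wild}.
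\end{thm}

For harmonic maps from $B^3$ into $\sph^2$, the existence of a non-constant weak solution with constant trace was asked in \cite{Riv} and proved recently by Ziener \cite{Ziener}. As in \cite{Ziener}, we use a symmetry and a parity obstruction to make the constant map too expensive. We leave open the case of constant data on domains without symmetry.

\medskip

Finally we turn to the other exponents. For $s\in(\frac12,1)$ and $n=2$, the existence of everywhere discontinuous solutions is stated as an open problem in \cite[Remark 1.4]{MPS}. This case turns out to be much simpler than $s=\frac12$, because topological singularities pass to weak limits. One can therefore prescribe them and minimize, as is done in \cite{Badran} for a different purpose.

\begin{thm}\label{thms}
Let $s\in(\frac12,1)$, $n\ge2$, let $g:\R^n\to\sph^1$ be any map with $E_s(g)<\infty$, and let $K\subset\Omega$ be relatively closed. Then there is a weakly $s$-harmonic map $u:\R^n\to\sph^1$, equal to $g$ outside $\Omega$, whose essential range on every neighborhood of every point of $K$ is $\sph^1$, and such that $\sing(u)\setminus K$ has dimension at most $n-2$ and is at most countable if $n=2$. In particular, for $K=\Omega$ it satisfies \eqref{wild}.
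\end{thm}

For $s<\frac12$ every finite energy map with values in $\{-1,1\}$ is a weak solution, while for $n\le 2s$ all weak solutions are smooth, see \cite[Remark 1.4 and Thm. 1.1]{MPS}. Theorems \ref{mainthm} and \ref{thms} cover all the remaining cases: weakly $s$-harmonic maps into spheres have no partial regularity as soon as $n>2s$.

\section{Phases of maps in $H^\frac12$}\label{s:phases}

For $a,b\in\mathbb{C}$ we write $a\cdot b=\re(\bar ab)$ and $a\wedge b=\im(\bar ab)$. Vector fields and vector measures are identified with $1$-forms, so that they can be pulled back by diffeomorphisms. Points of $\R^{n+1}_+$ are written $X=(x,y)$ with $y>0$, and $\tilde u$ is the Poisson extension of $u$. The standard facts that we need about $\tilde u$ and about \eqref{EL} are recalled in the Appendix. For functions of bounded variation we refer to \cite{AFP}.

Given an open set $O\subset\R^n$ and $w\in H^\frac12_{\loc}(O,\mathbb{C})$, we define $j(w)=w\wedge\nabla w$ through the duality between $H^{-\frac12}$ and $H^\frac12$:
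$$\langle j(w),Y\rangle:=\im\sum_{l=1}^n\langle\de_lw,\bar wY_l\rangle,\qquad Y\in C^\infty_c(O,\R^n).$$
This is a continuous quadratic map from $H^\frac12_{\loc}$ into the distributions. In dimension one its integral is $2\pi$ times the degree, see \cite[Sec. 2]{HM}.

\begin{lem}\label{l:j}
Let $v,w\in H^\frac12_{\loc}(O,\sph^1)$, $\psi\in H^\frac12_{\loc}(O,\R)$, and let $\Phi$ be a smooth diffeomorphism of $O$. Then
$$j(vw)=j(v)+j(w),\qquad j(e^{i\psi})=\nabla\psi,\qquad j(w\circ\Phi)=\Phi^*j(w).$$
If also $w\in W^{1,1}_{\loc}$, then $j(w)$ coincides with the pointwise product $w\wedge\nabla w$.
\end{lem}

\begin{proof}
For the mollifications $v_\tau,w_\tau,\psi_\tau$ we have
$$j(v_\tau w_\tau)=|w_\tau|^2j(v_\tau)+|v_\tau|^2j(w_\tau),\quad j(e^{i\psi_\tau})=\nabla\psi_\tau,\quad j(w_\tau\circ\Phi)=\Phi^*j(w_\tau).$$
By Vitali's theorem, composition with a Lipschitz function is continuous on $H^\frac12_{\loc}$. Hence $v_\tau w_\tau\to vw$, $|w_\tau|^2\bar v_\tau\to\bar v$, $|v_\tau|^2\bar w_\tau\to\bar w$ and $e^{i\psi_\tau}\to e^{i\psi}$ in $H^\frac12_{\loc}$, and the three identities pass to the limit. If $w\in W^{1,1}_{\loc}$, then $w_\tau\wedge\nabla w_\tau\to w\wedge\nabla w$ in $L^1_{\loc}$.
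\end{proof}

Since $E(vw)^\frac12\le E(v)^\frac12+E(w)^\frac12$ for maps into $\sph^1$, the lemma shows that $\M{X}$ is an additive group and that $\mu_{\phi+\psi}=\mu_\phi+\mu_\psi$. We shall use three kinds of phases $\psi\in\M{X}$, all vanishing outside $\Omega$:
\begin{enumerate}
\item[(a)] $\psi\in H^\frac12(\R^n,\R)$, for which $\mu_\psi=0$;
\item[(b)] $\psi\in BV(\R^n,2\pi\mathbb{Z})$, for which $\mu_\psi=\nabla\psi$;
\item[(c)] $\psi\in BV(\R^n,\R)$ with $e^{i\psi}-1\in H^\frac12\cap W^{1,1}$, for which $\mu_\psi$ is the jump part of $\nabla\psi$, by the chain rule.
\end{enumerate}

The next lemma localizes the formula expressing the degree as the integral of the Jacobian of an extension.

\begin{lem}\label{l:jac}
Let $V\in H^1(\R^{n+1}_+,\mathbb{C})$ have trace $v$, and set
$$G_V:=2\int_0^\infty\nabla_xV\wedge\de_yV\,dy,\qquad\beta_V:=\int_0^\infty V\wedge\de_yV\,dy.$$
Then
\begin{equation}\label{jac}
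j(v)=G_V-\nabla\beta_V,\qquad\|G_V\|_{L^1}\le\int_{\R^{n+1}_+}|\nabla V|^2dX.
\end{equation}
If $(V_k)$ is bounded in $H^1$ and $V_k\to V$ in $L^2$, then $\beta_{V_k}\to\beta_V$ in $L^1(\R^n)$.
\end{lem}

\begin{proof}
The inequality follows from $2|\nabla_xV\wedge\de_yV|\le|\nabla V|^2$. For smooth $V$ with compact support we integrate in $y$ the identity
$$-\de_y(V\wedge\nabla_xV)=2\nabla_xV\wedge\de_yV-\nabla_x(V\wedge\de_yV),$$
and the general case of \eqref{jac} follows by density. For the last assertion, notice that the traces $v_k$ converge to $v$ in $L^2$, and integrate by parts to get
$$\beta_{V_k}-\beta_V=(v_k-v)\wedge v+\int_0^\infty(V_k-V)\wedge\de_y(V_k+V)\,dy.$$
Both terms tend to $0$ in $L^1$.
\end{proof}

We end with a lifting lemma, in the spirit of \cite{BBM2} and \cite{DI}. It will only be used for Theorem \ref{thmK}.

\begin{lem}\label{l:lift}
Let $w:\R^n\to\sph^1$ satisfy $w-1\in H^\frac12$ and $j(w)=G-\nabla\beta$, with $G,\beta\in L^1$. Assume that $w=1$ and $\beta=0$ outside a ball $B\subset\Omega$. Then there is $\psi\in\M{X}$, vanishing outside $B$, with $e^{i\psi}=w$ and $\|\mu_\psi\|\le\|G\|_{L^1}$.
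\end{lem}

\begin{proof}
On almost every line parallel to the $l$-th axis, $w$ belongs to $H^\frac12_{\loc}$, hence it has the form $e^{i\alpha}$ with $\alpha\in H^\frac12_{\loc}(\R,\R)$, by the one-dimensional lifting theorem of \cite{BBM1}. By Plancherel's theorem the pairing which defines the $l$-th component of $j(w)$ can be computed line by line. Therefore $(\alpha+\beta)'=G_l$ on almost every such line. It follows that $w_*:=we^{i\beta}$ belongs to $W^{1,1}_{\loc}$ and $\nabla w_*=iw_*G$.

For $t\in(0,2\pi)$ let $\ell_t:\sph^1\to(t-2\pi,t]$ be the branch of the argument, and let $\ell_{t,\tau}$ be its convolution with a periodic mollifier $\rho_\tau$. Then
$$\nabla(\ell_{t,\tau}\circ w_*)-G=-2\pi\rho_\tau(\arg w_*-t)\,G,$$
and the $L^1$-norm of the right-hand side has mean value $\|G\|_{L^1}$ with respect to $t$. For a.e. $t$ we have $\ell_{t,\tau}\circ w_*\to\ell_t\circ w_*$ in $L^1_{\loc}$ as $\tau\to0$. By Fatou's lemma there is $t$ with $\|\nabla(\ell_t\circ w_*)-G\|\le\|G\|_{L^1}$. We take $\psi:=\ell_t\circ w_*-\beta$.
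\end{proof}

\section{Weak convergence and surgeries}

\subsection{Walls under weak convergence}

In the proof of Theorem \ref{thmK} we shall need a weight. Let $\M{P}$ be the set of pairs $(S,\theta)$ with $S\in\M{M}$ and $\theta\in C^0(\R^n,[\frac12,1])$. It is a complete metric space for the distance $\|S-S'\|+\|\theta-\theta'\|_{L^\infty}$. We set
$$F_{S,\theta}(\phi):=E(u_\phi)+\int_{\R^n}\theta\,d|\mu_\phi-S|,$$
so that $F_S=F_{S,1}$. A weakly converging sequence can create a new wall in the limit. The following proposition, which is the analog of the semicontinuity theorem of \cite{BBC} and of \cite[Prop. 3.1]{HM}, shows that the loss of energy pays for it.

\begin{prop}\label{p:jump}
Let $(\phi_k)\subset\M{X}$ satisfy $E(u_{\phi_k})+\|\mu_{\phi_k}\|\le C$. Then, up to a subsequence, $\phi_k\to\phi$ in $L^1$ for some $\phi\in\M{X}$, and
$$F_{S,\theta}(\phi)\le\liminf_{k\to\infty}F_{S,\theta}(\phi_k)\quad\text{for every }(S,\theta)\in\M{P}.$$
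\end{prop}

\begin{proof}
Set $w_k:=e^{i\phi_k}=\bar u_0u_{\phi_k}$. The functions $w_k-1$ vanish outside $\Omega$ and are bounded in $H^\frac12(\R^n)$. Up to a subsequence there is $w:\R^n\to\sph^1$ such that $h_k:=w_k-w$ tends to $0$ weakly in $H^\frac12$, strongly in $L^2$ and a.e.

Let $V_k$ be the Poisson extension of $w_k-1$. By \eqref{ext1} and Lemma \ref{l:jac}, $\beta_{V_k}$ converges in $L^1$. Since $j(w_k)=j(w_k-1)+\nabla\im w_k$, the integrable functions $f_k:=\phi_k+\beta_{V_k}-\im w_k$ satisfy
$$\nabla f_k=\mu_{\phi_k}+G_{V_k},$$
which is bounded in $\M{M}$. By the Sobolev inequality and compactness in $BV$, $(f_k)$ is precompact in $L^1_{\loc}$. Hence, along a subsequence, $\phi_k\to\phi$ in $L^1$, and $e^{i\phi}=w$.

Because $h_k\rightharpoonup0$, we have $j(w_k)-j(w)-j(h_k)\to0$ as distributions. Moreover $j(h_k)=G_{\tilde h_k}-\nabla\beta_{\tilde h_k}$, with $\beta_{\tilde h_k}\to0$ in $L^1$ and $\|G_{\tilde h_k}\|_{L^1}\le E(h_k)$. Therefore
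$$\mu_{\phi_k}+G_{\tilde h_k}\to\nabla\phi-j(w)$$
as distributions, and the left-hand side is bounded in $\M{M}$. Thus $\phi\in\M{X}$ and, since $\theta\le1$,
\begin{equation}\label{lsc1}
\int\theta\,d|\mu_\phi-S|\le\liminf_{k\to\infty}\left(\int\theta\,d|\mu_{\phi_k}-S|+E(h_k)\right).
\end{equation}
Finally $u_{\phi_k}=u_\phi+u_0h_k$, and
$$(u_0h_k)(x)-(u_0h_k)(\xi)=u_0(x)\big(h_k(x)-h_k(\xi)\big)+h_k(\xi)\big(u_0(x)-u_0(\xi)\big).$$
In the weighted $L^2$-space of \eqref{energy}, the first term on the right tends to $0$ weakly and the second one strongly, by dominated convergence. This gives $E(u_{\phi_k})=E(u_\phi)+E(h_k)+o(1)$, and we conclude with \eqref{lsc1}.
\end{proof}

We now set
$$\M{U}(S,\theta):=\{u_\phi:\phi\text{ minimizes }F_{S,\theta}\text{ in }\M{X}\},$$
and for a ball $B\Subset\Omega$ and $m\in\mathbb{N}$,
$$\M{A}(B,m):=\left\{(S,\theta)\in\M{P}\ :\ \|u\|_{C^{1,1}(B)}\le m\text{ for some }u\in\M{U}(S,\theta)\right\}.$$

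\begin{cor}\label{c:min}
The following hold.
\begin{enumerate}
\item[(i)] $\M{U}(S,\theta)$ is never empty. Every $u\in\M{U}(S,\theta)$ is weakly half-harmonic and satisfies $E(u)\le E(u_0)+\|S\|$.
\item[(ii)] If the essential range of $u\in\M{U}(S,\theta)$ on a ball $B\subset\Omega$ is not $\sph^1$, then $u$ is stationary in $B$.
\item[(iii)] The sets $\M{A}(B,m)$ are closed in $\M{P}$.
\end{enumerate}
\end{cor}

\begin{proof}
A minimizer $\phi$ exists by Proposition \ref{p:jump}, and the bound on the energy of $u=u_\phi$ follows by comparison with the phase $0$. If $\psi$ is a phase of type (a), then $\mu_{\phi+\psi}=\mu_\phi$, hence
\begin{equation}\label{outer}
E(u)\le E(ue^{i\psi}).
\end{equation}
For bounded $\psi$ we replace $\psi$ by $t\psi$ and differentiate at $t=0$. This gives \eqref{EL3}, which is equivalent to \eqref{EL}.

Under the assumption of (ii), a branch of the argument is Lipschitz on the essential range of $u|_B$, so that $u=e^{i\alpha}$ in $B$ with $\alpha\in H^\frac12(B,\R)$. If $\Phi_t$ is the flow of a vector field supported in $B$, then \eqref{outer} with $\psi=\alpha\circ\Phi_t-\alpha$ reads $E(u)\le E(u\circ\Phi_t)$.

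For (iii), let $(S_k,\theta_k)\to(S,\theta)$, and let $\phi_k$ minimize $F_{S_k,\theta_k}$, with $\|u_{\phi_k}\|_{C^{1,1}(B)}\le m$. Comparison with $0$ shows that Proposition \ref{p:jump} applies; call $\phi$ the limit. For every $\psi\in\M{X}$ we have
$$|F_{S_k,\theta_k}(\psi)-F_{S,\theta}(\psi)|\le\|S_k-S\|+\|\theta_k-\theta\|_{L^\infty}\|\mu_\psi-S\|.$$
Hence $F_{S,\theta}(\phi)\le\liminf F_{S_k,\theta_k}(\phi_k)\le F_{S,\theta}(\psi)$, so that $\phi$ is a minimizer. By the Arzel\`a-Ascoli theorem $\|u_\phi\|_{C^{1,1}(B)}\le m$.
\end{proof}

\subsection{Surgeries}

We now compute the cost of removing a piece of wall. Instead of cutting and gluing, we multiply $u$ by a Blaschke factor in the normal variable, whose width varies along the wall. Notice that $\lambda_u$ is continuous in any open set where $u$ is of class $C^1$.

\begin{lem}\label{strictestimate}
Let $u\in\M{E}_g$ be weakly half-harmonic, and of class $C^1$ in an open set $O\subset\Omega$. Let $\Sigma\subset O$ be a smooth embedded hypersurface with a smooth unit normal $\nu$, let $\eta$ be the square of a function in $C^\infty_c(\Sigma,\R)$, and set $\Sigma_\eta:=\{\eta>0\}$. Then for $\ve>0$ small there is $\psi_\ve\in\M{X}$ such that $\mu_{\psi_\ve}=-2\pi\nu\,\Hm\res\Sigma_\eta$ and, as $\ve\to0$,
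$$E(ue^{i\psi_\ve})\le E(u)+2\pi\Hm(\Sigma_\eta)-4\pi\ve\int_\Sigma\big(\lambda_u-j(u)\cdot\nu\big)\eta\,d\Hm+o(\ve).$$
\end{lem}

\begin{proof}
Choose $r\in(0,1)$ such that $x=p+t\nu(p)$, for $p\in\Sigma$ near $\supp\eta$ and $|t|<2r$, defines coordinates on an open subset of $O$. In these coordinates
\begin{equation}\label{vol}
dx=\big(1+\kappa(p)t+O(t^2)\big)\,dt\,d\Hm(p)
\end{equation}
for a smooth function $\kappa$, and $\nabla_x=\nu\de_t+\nabla'$ with $\nabla'$ orthogonal to $\nu$. Set
$$z:=t+iy,\qquad c:=\ve\eta(p),\qquad\rho:=|z+ic|,$$
and fix a smooth function $\chi$ equal to $1$ on $[0,\frac r2]$ and to $0$ on $[r,\infty)$. For $\ve$ so small that $c<\frac r4$ we define
$$W:=\begin{cases}\dfrac{z-ic}{z+ic}-1&\text{for }|z|\le\frac r2\\[3mm]
\exp\left(-2i\chi(|z|)\arctan\dfrac cz\right)-1&\text{for }|z|\ge\frac r2,\end{cases}
\qquad\psi_\ve:=-2\chi(|t|)\arctan\frac ct,$$
both extended by $0$. The boundary value of $W$ is $h:=e^{i\psi_\ve}-1$.

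For $|z|\ge\frac r2$ we have $|W|+|\nabla W|\le C\ve$, so this region contributes $O(\ve^2)$ to all the quadratic expressions below. For $|z|<\frac r2$ we have $W=-2ic/(z+ic)$, hence
\begin{equation}\label{W}
\begin{gathered}
|W|=\frac{2c}{\rho},\qquad|\nabla'W|\le C\frac{|\nabla c|}{\rho},\\
|\de_tW|^2+|\de_yW|^2=\frac{8c^2}{\rho^4},\qquad W\wedge\de_tW=\frac{4c^2(y+c)}{\rho^4}.
\end{gathered}
\end{equation}
For $c>0$ one computes
\begin{equation}\label{integrals}
\int_{\R^2_+}\frac{8c^2}{\rho^4}dtdy=2\pi,\qquad\int_{\R^2_+}\frac{4c^2(y+c)}{\rho^4}dtdy=2\pi c,\qquad\int_\R\frac{4c^2}{t^2+c^2}dt=4\pi c.
\end{equation}
Since $|\nabla\eta|^2\le C\eta$, we also have
\begin{equation}\label{err}
\int_{\Sigma_\eta}\int_{|z|<r,\,y>0}\frac{c^2+|\nabla c|^2}{\rho^2}\,dtdy\,d\Hm\le C\ve^2\int_{\Sigma_\eta}\eta\log\frac1{\ve\eta}\,d\Hm=o(\ve).
\end{equation}
In particular $W\in H^1(\R^{n+1}_+)$ and $h\in H^\frac12(\R^n)$. The function $\psi_\ve$ is smooth for $t\ne0$, where $|\nabla\psi_\ve|=|\nabla h|$ is integrable, by \eqref{W} at $y=0$. Its traces from the sides $\pm t>0$ are $\mp\pi$ on $\Sigma_\eta$ and $0$ elsewhere. Hence it is a phase of type (c), and $\mu_{\psi_\ve}$ is as claimed.

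Testing \eqref{EL2} with $uh$, and using $2\re h=-|h|^2$, we get
\begin{equation}\label{est0}
E(u+uh)=E(u)+E(uh)-\int\lambda_u|h|^2dx.
\end{equation}
The function $u(x)W(x,y)$ extends $uh$, so that by \eqref{ext1}
\begin{equation}\label{est1}
E(uh)\le\int_{\R^{n+1}_+}\Big(|\nabla W|^2+2j(u)\cdot(W\wedge\nabla_xW)+|j(u)|^2|W|^2\Big)dX.
\end{equation}
By \eqref{err}, the terms bounded by $|W|^2+|\nabla'W|^2$ contribute $o(\ve)$. When we integrate $8c^2\rho^{-4}$ with respect to \eqref{vol}, the term $\kappa t$ disappears because it is odd in $t$, and the term $O(t^2)$ is again controlled by \eqref{err}. Thus
\begin{equation}\label{est2}
\int|\nabla W|^2dX\le2\pi\Hm(\Sigma_\eta)+o(\ve).
\end{equation}
The second and third integrands in \eqref{integrals}, divided by $c$, concentrate at the origin as $c\to0$. Since $j(u)$ and $\lambda_u$ are continuous, dominated convergence gives
\begin{equation}\label{est3}
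\begin{split}
\int2\,j(u)\cdot\nu\ W\wedge\de_tW\,dX&=4\pi\ve\int_\Sigma j(u)\cdot\nu\ \eta\,d\Hm+o(\ve),\\
\int\lambda_u|h|^2dx&=4\pi\ve\int_\Sigma\lambda_u\,\eta\,d\Hm+o(\ve).
\end{split}
\end{equation}
The lemma follows from \eqref{est0}--\eqref{est3}.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{mainthm2}}\label{s:main}

We say that $S\in\M{M}$ is \emph{integral} in an open set $O$ if every point of $O$ lies in a ball $B$ in which $S=2\pi\nabla f_0$ for some $f_0\in BV(B,\mathbb{Z})$. The first lemma restricts the direction of the wall in the regular set.

\begin{lem}\label{l:wall}
Let $\phi$ minimize $F_{S,\theta}$, and set $u:=u_\phi$, $M:=\mu_\phi-S$. Let $O\subset\Omega$ be an open set in which $\theta=1$, $S$ is integral, and $u$ and $u_0$ are of class $C^1$. Then
\begin{equation}\label{wall}
j(u)\cdot M\ge\lambda_u|M|\quad\text{as measures in }O.
\end{equation}
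\end{lem}

\begin{proof}
We work in a small ball $B\Subset O$, in which $S=2\pi\nabla f_0$ and $e^{i\phi}=e^{i\alpha}$ with $\alpha\in C^1(\cl B)$. There $M=2\pi\nabla f$, where $f:=\frac{\phi-\alpha}{2\pi}-f_0\in BV(B,\mathbb{Z})$. With $L_k:=\{f\ge k\}$, the coarea formula gives
\begin{equation}\label{coarea}
M=2\pi\sum_{k\in\mathbb{Z}}\nabla\mathbf{1}_{L_k},\qquad|M|=2\pi\sum_{k\in\mathbb{Z}}|\nabla\mathbf{1}_{L_k}|\qquad\text{in }B.
\end{equation}
Suppose that a set $L$ of finite perimeter differs from $L_k$ only in a compact subset of $B$. Adding $2\pi(\mathbf{1}_L-\mathbf{1}_{L_k})$ to $\phi$ does not change $u$, and replaces $L_k$ by $L$ in the first sum. By minimality $|\nabla\mathbf{1}_{L_k}|(B)\le|\nabla\mathbf{1}_L|(B)$, that is, $L_k$ minimizes the perimeter in $B$. By De Giorgi's theorem (see \cite[Ch. 8]{Giusti}) its reduced boundary $\Sigma_k$ in $B$ is a smooth hypersurface, and $\nabla\mathbf{1}_{L_k}=\nu_k\Hm\res\Sigma_k$ for a smooth unit normal $\nu_k$.

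Assume that $j(u)\cdot\nu_k<\lambda_u$ at some point of $\Sigma_k$, and apply Lemma \ref{strictestimate} to $\Sigma=\Sigma_k$, with $\eta\not\equiv0$ supported where this inequality holds. By \eqref{coarea}, adding $\psi_\ve$ to $\phi$ lowers the mass of the wall by at least $2\pi\Hm(\Sigma_\eta)$. For $\ve$ small it raises $E$ by strictly less, a contradiction. Hence $j(u)\cdot\nu_k\ge\lambda_u$ on $\Sigma_k$, and summing over $k$ we obtain \eqref{wall}.
\end{proof}

We now define the measure which forces a singularity. For $k\ge1$ let $D_k$ be the $(n-1)$-dimensional disk in $\{x_n=0\}$ with center $p_k:=2^{-k}e_1$ and radius $2^{-k-2}$. These disks have disjoint closures. Set
\begin{equation}\label{defZ}
Z:=2\pi\sum_{k=1}^\infty(-1)^kk\ e_n\,\Hm\res D_k\ \in\M{M},
\end{equation}
and let $Z_{x_0}$ be the translate of $Z$ by $x_0$. Then $Z$ is integral outside the closed $\Hm$-null set $N$ formed by the origin and the relative boundaries of the disks.

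\begin{lem}\label{l:force}
Let $x_0\in\Omega\setminus\sing(u_0)$, and assume that $S=Z_{x_0}$ and $\theta=1$ in a neighborhood of $x_0$. Then no non-constant map $u\in\M{U}(S,\theta)$ is of class $C^1$ in a neighborhood of $x_0$.
\end{lem}

\begin{proof}
Take $x_0=0$ and assume that $u=u_\phi$ is $C^1$ near $0$. Since $u$ is not constant in $\R^n$, we have $3\delta:=\lambda_u(0)>0$. Set $b:=j(u)(0)$. Choose $r>0$ so small that in $B_{3r}\subset\Omega$ we have $S=Z$, $\theta=1$, $u,u_0\in C^1$ and
$$\lambda_u\ge2\delta,\qquad|j(u)-b|\le\delta.$$
As in the previous proof, $\mu_\phi=2\pi\nabla f$ in $B_{2r}$ for some $f\in BV(B_{2r},\mathbb{Z})$. The wall $M=2\pi\nabla f-Z$ does not charge $N$, hence \eqref{wall} holds in all of $B_{2r}$. Consequently, if $|\xi-b|<\delta$,
$$\xi\cdot M\ge j(u)\cdot M-2\delta|M|\ge0.$$
The inequality $\xi\cdot M\ge0$ is preserved when $\xi$ is multiplied by a positive number. We can therefore find an open ball $Q\subset B_r$, on which $\xi_n$ has a constant sign $\sigma\in\{-1,1\}$, such that
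\begin{equation}\label{monot}
2\pi\,\xi\cdot\nabla f\ge\xi\cdot Z\quad\text{in }B_{2r},\text{ for every }\xi\in Q.
\end{equation}
Fix $k$ with $|p_k|<r$ and $\xi\in Q$. The segment from $p_k-\xi$ to $p_k+\xi$ meets $\{x_n=0\}$ only at $p_k$, so in a neighborhood of it we have $Z=2\pi(-1)^kk\,\nabla\mathbf{1}_{\{x_n>0\}}$. Mollifying \eqref{monot} at a sufficiently small scale $\tau$ and integrating along the segment, we find
$$f_\tau(p_k+\xi)-f_\tau(p_k-\xi)\ge\sigma(-1)^kk.$$
Letting $\tau\to0$, the same inequality holds for $f$ and a.e. $\xi\in Q$. Integrating over $Q$ yields
$$\sigma(-1)^kk\,|Q|\le2\|f\|_{L^1(B_{2r})}$$
for all large $k$, which is impossible.
\end{proof}

\noindent\emph{Proof of Theorem \ref{mainthm2} (completed).} By Corollary \ref{c:min} (i), only the last assertion remains to be proven. Fix a ball $B\Subset\Omega$ and $m\in\mathbb{N}$. The set
$$\M{O}(B,m):=\{S\in\M{M}:(S,1)\notin\M{A}(B,m)\}$$
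is open by Corollary \ref{c:min} (iii), and we claim that it is dense. Given $S\in\M{M}$, by Theorem \ref{thmreg} there is $x_0\in B\setminus\sing(u_0)$ which is not an atom of $S$. Then
\begin{equation}\label{modif}
S^{x_0,r}:=S\res(\R^n\setminus B_r(x_0))+Z_{x_0}\res B_r(x_0)
\end{equation}
converges to $S$ in $\M{M}$ as $r\to0$. No map in $\M{E}_g$ is constant, hence $S^{x_0,r}\in\M{O}(B,m)$ by Lemma \ref{l:force}, and the claim is proven.

By Baire's theorem, the intersection of the sets $\M{O}(B,m)$, over all $m$ and all balls $B\Subset\Omega$ with rational center and radius, is a dense $G_\delta$. Let $S$ belong to it and let $u\in\M{U}(S,1)$. Then $u$ is not smooth in any open subset of $\Omega$. If \eqref{wild} failed on some ball, $u$ would be stationary there by Corollary \ref{c:min} (ii), hence smooth in a smaller ball by Theorem \ref{thmreg}. This proves \eqref{wild}.\hfill$\square$

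\medskip

\noindent\emph{Proof of Theorem \ref{mainthm}.} Applying Theorem \ref{mainthm2} with $\|S\|\to0$ we obtain solutions satisfying \eqref{wild} whose energies tend to $E(u_0)$. By Theorem \ref{thmreg} none of them minimizes $E$, so infinitely many of them are distinct.\hfill$\square$

\section{Proof of Theorem \ref{thmK}}

In this section $n=2$. We shall choose $\theta=1$ on $K$ and $\theta<1$ elsewhere in $\Omega$. That a weight smaller than $1$ restores partial regularity was discovered, for harmonic maps into $\sph^2$, by Bethuel and Brezis \cite{BB}. We need the following version of their result.

\begin{prop}\label{p:reg}
Let $u\in\M{U}(S,\theta)$ and let $O\subset\Omega$ be an open set in which $u_0$ and $\theta$ are smooth, $\theta<1$ and $S$ is integral. Then $\sing(u)$ has no accumulation point in $O$.
\end{prop}

\begin{proof}
Write $u=u_\phi$ for a minimizer $\phi$, $M:=\mu_\phi-S$ and $U:=\tilde u$. We work in a small disk $B\Subset O$, in which $\theta\le\theta_0<1$, $S=2\pi\nabla f_0$ with $f_0\in BV(B,\mathbb{Z})$, and $u_0=e^{i\alpha}$ with $\alpha$ smooth. For $B_r(x)\Subset B$ we call $B_r^+(x)\subset\R^3_+$ the half-ball with base $B_r(x)$, and
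$$e(x,r):=\frac1r\int_{B_r^+(x)}|\nabla U|^2dX.$$
By the Poincar\'e and trace inequalities, if $V\in H^1(B_r^+(x),\mathbb{C})$ maps the base into $\sph^1$, then
\begin{equation}\label{poinc}
\min_{P\in\sph^1}\int_{B_r^+(x)}|V-P|^2dX\le Cr^2\int_{B_r^+(x)}|\nabla V|^2dX.
\end{equation}

\noindent\textbf{Step 1: A Caccioppoli inequality.} Let $V\in H^1(B_r^+(x),\mathbb{C})$ agree with $U$ on the hemisphere and map the base into $\sph^1$. Extend it by $U$, and call $v\in\M{E}_g$ its trace. We multiply $U$ and $V$ by a cut-off function equal to $1$ near $\cl{B_r^+(x)}$, apply Lemma \ref{l:jac} to both and subtract. This gives $j(v\bar u)=G-\nabla\beta$, where $G$ and $\beta$ vanish outside $B_r(x)$ and
$$\|G\|_{L^1}\le\int_{B_r^+(x)}\left(|\nabla U|^2+|\nabla V|^2\right)dX.$$
Let $\psi$ be the phase of $v\bar u$ given by Lemma \ref{l:lift}. From $F_{S,\theta}(\phi)\le F_{S,\theta}(\phi+\psi)$ we get $E(u)\le E(v)+\theta_0\|G\|_{L^1}$, and by \eqref{ext3}
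$$\int_{B_r^+(x)}|\nabla U|^2dX\le\frac{1+\theta_0}{1-\theta_0}\int_{B_r^+(x)}|\nabla V|^2dX.$$
We use this on the concentric half-balls of radius between $\frac r2$ and $r$, with the competitors given by Lemma \ref{l:ext}, and average over the radius. We obtain, for every $\tau\in(0,1)$ and $P\in\sph^1$,
\begin{equation}\label{cacc}
e\left(x,\tfrac r2\right)\le C\tau\,e(x,r)+\frac{C}{\tau r^3}\int_{B_r^+(x)}|U-P|^2dX,\qquad C=C(\theta_0).
\end{equation}

\noindent\textbf{Step 2: Small energy implies continuity.} We use the blow-up argument of \cite{HKL}. We claim that there are $\sigma\in(0,\frac14)$ and $\ve_0>0$ such that $e(x,r)\le\ve_0$ implies $e(x,\sigma r)\le\frac12e(x,r)$.

If this fails for a given $\sigma$, then rescaling and rotating we find harmonic functions $U_k$ on $B_1^+$ with
$$\ve_k^2:=\int_{B_1^+}|\nabla U_k|^2dX\to0,\qquad\frac1\sigma\int_{B_\sigma^+}|\nabla U_k|^2dX>\frac{\ve_k^2}2,$$
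such that $W_k:=(U_k-1)/\ve_k$ is bounded in $H^1$ by a universal constant, thanks to \eqref{poinc}. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a harmonic function $W$. On the base $2\re W_k=-\ve_k|W_k|^2$, hence $\re W=0$ there. By \eqref{ext2} and \eqref{EL3},
$$\int_{B_1^+}(U_k\wedge\nabla W_k)\cdot\nabla\zeta\,dX=0$$
for every smooth $\zeta$ vanishing near the hemisphere. Since $U_k\to1$ in $L^2$, $\im W$ satisfies the homogeneous Neumann condition on the base. By reflection, $W(0)=ib$ with $b\in\R$ and $|W(X)-ib|\le C|X|$ in $B_{1/2}^+$. We apply \eqref{cacc} to $U_k$ with radius $2\sigma$, $P=e^{i\ve_kb}$ and $\tau=\sigma^{3/2}$, divide by $\ve_k^2$ and pass to the limit. This gives
$$\frac12\le C\left(\frac\tau\sigma+\frac{\sigma^2}\tau\right)=2C\sqrt\sigma,$$
which is false for $\sigma$ small. The claim is proven.

If $e(x,r)\le\frac{\ve_0}2$, we can iterate the claim at all $x'\in B_{r/2}(x)$, starting from the radius $\frac r2$. Then $e(x',\rho)$ decays like a power of $\rho$, uniformly in $x'$. As $e(x',\rho)$ controls the mean square oscillation of $u$ on $B_\rho(x')$, $u$ is H\"older continuous near $x$ by Campanato's theorem. In other words
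\begin{equation}\label{lower}
e(x,r)>\frac{\ve_0}2\quad\text{whenever }x\in\sing(u)\text{ and }B_r(x)\Subset B.
\end{equation}

\noindent\textbf{Step 3: Monotonicity.} In $B$, the function $\vp:=\phi+\alpha-2\pi f_0$ satisfies $e^{i\vp}=u$ and $\nabla\vp-j(u)=M$. Fix a disk $B_{r_0}(x)\Subset B$ and take $x$ as the origin. Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $r<r_0$ let $\Phi_t$ be the flow of $Y(X):=\chi(|X|/r)X$, which preserves $\R^3_+$ and its boundary. By Lemma \ref{l:j}, adding $\vp\circ\Phi_{-t}-\vp\in\M{X}$ to $\phi$ changes $u$ into $u\circ\Phi_{-t}$ and $M$ into $\Phi_{-t}^*M$. Writing $M=\nu|M|$ and using \eqref{ext3}, we see that
$$t\mapsto\int_{B_{r_0}^+}|\nabla(U\circ\Phi_{-t})|^2dX+\int_{B_{r_0}}(\theta\circ\Phi_t)\,|D\Phi_t\,\nu^\perp|\,d|M|$$
is minimal at $t=0$. Therefore
\begin{multline*}
\int\Big(|\nabla U|^2\,\mathrm{div}\,Y-2\sum_{a,b=1}^3\de_aU\cdot\de_bU\,\de_aY_b\Big)dX\\
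+\int\big(\theta\,\nu^\perp\cdot DY\nu^\perp+\nabla\theta\cdot Y\big)\,d|M|=0.
\end{multline*}
Set $\rho:=|X|$ and
$$m(r):=\int\chi(\rho/r)|\nabla U|^2dX+\int\chi(\rho/r)\,\theta\,d|M|.$$
Since $\nu^\perp\cdot DY\nu^\perp\ge\chi+\frac\rho r\chi'$ and $|\nabla\theta\cdot Y|\le Cr\theta\chi$, we obtain
$$\frac d{dr}\left(e^{Cr}\frac{m(r)}r\right)\ge\frac2{r^3}\int\rho\,|\chi'(\rho/r)|\,|\de_\rho U|^2dX.$$
Integrating in $r$ gives
\begin{equation}\label{mono}
\sup_{r<r_0/2}e(x,r)+\int_{B_{r_0/2}^+(x)}\frac{|\de_\rho U|^2}\rho\,dX\le\Lambda,
\end{equation}
where $\Lambda$ depends on $r_0$ but not on $x$.

\medskip

\noindent\textbf{Step 4: Conclusion.} Assume that singular points $x_k\ne0$ converge to $0\in B$. Set $r_k:=|x_k|$. By \eqref{mono}, up to a subsequence $U(r_k\,\cdot)$ converges, weakly in $H^1(B_2^+)$ and strongly in $L^2$, to a function $U_\infty$ which maps the base into $\sph^1$ and satisfies $\de_\rho U_\infty=0$. We may also assume that $x_k/r_k\to z$. For $\delta\in(0,\frac12)$ we apply \eqref{cacc} on $B^+_{\delta r_k}(x_k)$, with $P$ given by \eqref{poinc} for $U_\infty$ on $B_\delta^+(z)$. Using \eqref{lower} and \eqref{mono} and letting $k\to\infty$, we get
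$$\frac{\ve_0}2\le C\tau\Lambda+\frac C{\tau\delta}\int_{B_\delta^+(z)}|\nabla U_\infty|^2dX\le C\tau\Lambda+\frac C\tau\int_{\sph^2\cap B_{2\delta}^+(z)}|\nabla U_\infty|^2d\M{H}^2,$$
where the second inequality uses the homogeneity of $U_\infty$. Letting first $\delta\to0$ and then $\tau\to0$ we reach a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thmK} (completed).} By Theorem \ref{thmreg}, $\sing(u_0)$ is locally finite, so for $K=\emptyset$ we take $u=u_0$. Otherwise we enumerate $K\cap\sing(u_0)$, and add to $K$ a sequence in $\Omega\setminus\sing(u_0)$ which converges to its $l$-th point and stays within distance $2^{-l}$ of it, for every $l$. The new set is relatively closed and differs from $K$ by a countable set. We may therefore assume that $K$ has a countable dense subset $K_0$ disjoint from $\sing(u_0)$. Let $(x_l,B^l,m_l)_{l\ge1}$ enumerate the triples in which $x_l\in K_0$, $B^l\Subset\Omega$ is a disk with center $x_l$ and rational radius, and $m_l\in\mathbb{N}$.

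We call $(S,\theta)\in\M{P}$ \emph{tame} if
\begin{enumerate}
\item $S$ has no atoms, is supported in finitely many horizontal lines, and is integral outside a closed countable set;
\item $\theta$ is smooth, $\theta=1$ on $K$ and $\theta<1$ in $\Omega\setminus K$.
\end{enumerate}
There is a tame pair with $S=0$, since $\cl K$ is the zero set of a smooth function with values in $[0,\frac12]$.

We claim that, given $l$, arbitrarily close to any tame pair $(S,\theta)$ there is a tame pair which is not in $\M{A}(B^l,m_l)$ and agrees with $(S,\theta)$ outside $B_{1/l}(x_l)$. Indeed, for $r<\frac1l$ take $\chi\in C^\infty_c(B_r(x_l),[0,1])$ equal to $1$ near $x_l$, and consider, with the notation \eqref{modif},
$$\big(S^{x_l,r},\ \theta+\tau\chi(1-\theta)\big),\qquad0\le\tau\le1.$$
Since $\theta(x_l)=1$, these pairs tend to $(S,\theta)$ as $r\to0$, uniformly in $\tau$. They are tame for $\tau<1$, because $\de B_r(x_l)$ meets the lines in finitely many points. For $\tau=1$ the pair is not in $\M{A}(B^l,m_l)$, by Lemma \ref{l:force}. As this set is closed, the same is true for $\tau<1$ close to $1$, and the claim is proven.

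Using the claim inductively, we construct a decreasing sequence of closed balls of $\M{P}$, with tame centers and radii tending to $0$, such that the $l$-th ball is disjoint from $\M{A}(B^l,m_l)$ and its center agrees with the previous one outside $B_{1/l}(x_l)$. Let $(S,\theta)$ be the common point of these balls and take $u\in\M{U}(S,\theta)$.

If $u$ were continuous near a point of $K_0$, it would be smooth near that point, by Corollary \ref{c:min} (ii) and Theorem \ref{thmreg}. Then $(S,\theta)$ would belong to some $\M{A}(B^l,m_l)$, which is not the case. Hence $K_0\subset\sing(u)$, and so $K\subset\sing(u)$. On the other hand, on every open set $O\Subset\Omega\setminus K$ the pair $(S,\theta)$ coincides with a tame pair. Proposition \ref{p:reg} applies to $O$ minus a relatively closed countable set, and shows that $\sing(u)\cap O$ is at most countable.\hfill$\square$

\section{Proof of Theorem \ref{thmconst}}\label{s:const}

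We take $\Omega=B_1(0)$ and $u_0\equiv1$. Let $\vartheta$ be the polar angle of $(x_1,x_2)$. For an integer $k\ge8$, let $\Pi$ be the union of the $k$ hyperplanes on which $\sin(k\vartheta)=0$, and let $\Gamma$ be the group of order $2k$ generated by the reflections across them. We call a function $\phi$, or a measure $S$, \emph{odd} if
$$\phi\circ\gamma=(\det\gamma)\,\phi,\quad\text{respectively}\quad\gamma^*S=(\det\gamma)\,S,\qquad\text{for every }\gamma\in\Gamma.$$
If $\phi\in\M{X}$ is odd, so is $\mu_\phi$. We shall minimize $F_S$ among odd phases, for $S$ odd. The proof has three steps.

\medskip

\noindent\textbf{Step 1: Exclusion of the constant map.} Let $d(x)+\frac14$ be the distance from $x$ to the circle $\{x_1^2+x_2^2=\frac14,\ x_3=\dots=x_n=0\}$, and set $T:=\{d<0\}$. Define
\begin{equation}\label{defw}
w:=\frac\zeta{|\zeta|},\qquad\zeta:=kd+i\,(1-k^2d^2)_+\sin(k\vartheta).
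\end{equation}
Then $w=\pm1$ where $\pm d\ge\frac1k$, and in particular $w=1$ outside $B_{7/8}$. In the layer $|d|<\frac1k$ the functions $d$ and $\vartheta$ are part of a smooth coordinate system, $\zeta$ vanishes exactly on the compact $(n-2)$-dimensional manifold $\Pi\cap\de T$, and
$$|\nabla w|\le\frac{Ck}{|kd|+|\sin(k\vartheta)|}.$$
Hence $w-1\in W^{1,p}$ and $\|\nabla w\|_{L^p}^p\le C_pk^{p-1}$ for $1\le p<2$. Since $|w|=1$, it follows that
\begin{equation}\label{transl}
\|w(\cdot+\xi)-w\|_{L^2}^2\le C_p\min\{k^{p-1}|\xi|^p,\,1\}.
\end{equation}
With $p=\frac32$ this gives $E(w)\le C\sqrt k$.

Outside $\Pi$, let $\phi_0$ be the argument of $w$ taken in $[0,\pi]$ where $\sin(k\vartheta)>0$, and in $[-\pi,0]$ where $\sin(k\vartheta)<0$. This is an odd phase of type (c), which jumps exactly across $\Pi\cap T$, between $-\pi$ and $\pi$. Thus $S_0:=\mu_{\phi_0}$ satisfies
$$|S_0|=2\pi\,\Hm\res(\Pi\cap T),\qquad\|S_0\|=c_nk,$$
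with $c_n>0$ independent of $k$. We fix $k$ so large that $\|S_0\|>E(w)+2$.

Now let $\phi\in\M{X}$ be odd, with $e^{i\phi}$ constant. Then $\phi\in BV(\R^n,2\pi\mathbb{Z})$, and its traces on the two sides of $\Pi$ are opposite. Its jump across $\Pi$ is therefore a multiple of $4\pi$, and $\|\mu_\phi-S_0\|\ge\|S_0\|$. Consequently, if $\|S-S_0\|<1$,
$$F_S(\phi)>\|S_0\|-1>E(w)+1>F_S(\phi_0).$$
Hence for such $S$ no minimizer $\phi$ among odd phases has $u_\phi$ constant.

\medskip

\noindent\textbf{Step 2: Properties of the odd minimizers.} Let $S$ be odd, and redefine $\M{U}(S,1)$ and $\M{A}(B,m)$ using minimizers among odd phases. Oddness is preserved by $L^1$-convergence, so the existence of minimizers and Corollary \ref{c:min} (iii) are proven as before. Let $\phi$ be a minimizer and $u=e^{i\phi}$. Then $u\circ\gamma$ equals $u$ or $\bar u$, according to the sign of $\det\gamma$. For $\psi\in\M{X}$ set
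$$\psi^\sharp:=\sum_{\gamma\in\Gamma}(\det\gamma)\,\psi\circ\gamma,$$
which is odd. Since $E$ is invariant under $\Gamma$ and under complex conjugation, $E(u,i\psi^\sharp u)=2k\,E(u,i\psi u)$ for every $\psi$ as in \eqref{EL3}. The left-hand side vanishes by minimality, so $u$ is weakly half-harmonic in all of $\Omega$.

Let $B\Subset\Omega\setminus\Pi$ be a ball. Its $2k$ images under $\Gamma$ are disjoint. In the proof of Corollary \ref{c:min} (ii) we use the phase $(\alpha\circ\Phi_t-\alpha)^\sharp$. This amounts to replacing the vector field by the sum of its images under $\Gamma$, which multiplies the first variation by $2k$. Hence Corollary \ref{c:min} (ii) holds in $B$.

Lemma \ref{l:wall} also holds in $B$. Indeed, the competitor $\phi+2\pi(\mathbf{1}_L-\mathbf{1}_{L_l})^\sharp$ changes the mass of the wall by the same amount in each image of $B$, so the level sets $L_l$ still minimize the perimeter. We then apply Lemma \ref{strictestimate} to the union of the images of the hypersurface, with $\eta(\gamma p)=\eta(p)$ and $\nu(\gamma p)=(\det\gamma)\gamma\nu(p)$. The normal coordinate $t$ is odd, hence so is $\psi_\ve$, while $\lambda_u$ and $j(u)\cdot\nu$ are invariant. We reach the same contradiction as before. The proof of Lemma \ref{l:force} uses minimality only through Lemma \ref{l:wall}, so it applies at every $x_0\in\Omega\setminus\Pi$.

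\medskip

\noindent\textbf{Step 3: Conclusion.} The odd measures with $\|S-S_0\|<1$ form an open subset of a Banach space. For a ball $B\Subset\Omega\setminus\Pi$, those with $(S,1)\notin\M{A}(B,m)$ form an open subset of it. This subset is dense by Steps 1 and 2, as we see by performing the modification \eqref{modif} in $B_r(x_0)$ and, by odd reflection, in its images. As in Section \ref{s:main}, Baire's theorem gives $S$ such that every $u\in\M{U}(S,1)$ has essential range $\sph^1$ on every ball $B\Subset\Omega\setminus\Pi$. Every ball in $\Omega$ contains such a ball, and \eqref{wild} follows.\hfill$\square$

\section{Proof of Theorem \ref{thms}}

For $u\in H^\frac12_{\loc}(\Omega,\sph^1)$ let $Ju:=d(j(u))$ be the exterior derivative of $j(u)$ in $\Omega$. By Lemma \ref{l:j},
\begin{equation}\label{J}
J(uv)=Ju+Jv,\qquad J(e^{i\psi})=0\ \text{ for }\psi\in H^\frac12_{\loc},\qquad J(u\circ\Phi)=\Phi^*Ju.
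\end{equation}
Since $s>\frac12$, a sequence of maps into $\sph^1$ which converges a.e. and has bounded energy $E_s$ converges strongly in $H^\frac12_{\loc}(\Omega)$. Hence $J$ is continuous along such sequences.

Let $w$ be the map \eqref{defw} with $k=8$. By \eqref{transl} with $2s<p<2$ we have $w-1\in H^s(\R^n)$. The support of $Jw$, computed in $\R^n$, is contained in the $(n-2)$-dimensional manifold $\Pi\cap\de T$. It is not empty, because $w$ has degree $\pm1$ on small circles linking this manifold.

Let $v_0$ minimize $E_s$ with exterior datum $g$, and set $N_0:=\sing(v_0)$. If $K=\emptyset$ we take $u=v_0$. Otherwise choose a sequence $(y_l)\subset K$ having every point of $K$ as a cluster point. For $l\ge1$ we define inductively
$$w_l(x):=w\left(\frac{x-x_l}{r_l}\right),\qquad v_l:=v_{l-1}w_l,\qquad N_l:=N_{l-1}\cup\supp Jw_l,$$
where $B_{r_l}(x_l)\Subset(\Omega\cap B_{1/l}(y_l))\setminus N_{l-1}$, and we fix a test form $\omega_l$, supported in $B_{r_l}(x_l)$, with $\langle Jw_l,\omega_l\rangle=1$. This is possible because $N_{l-1}$ is relatively closed and nowhere dense. Since $n>2s$, we have $w_l-1\to0$ in $H^s(\R^n)$ as $r_l\to0$. We can therefore also require
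$$r_l\le2^{-l},\qquad E_s(w_l)\le4^{-l},\qquad|\langle Jw_l,\omega_m\rangle|\le2^{-l}\quad\text{for }1\le m<l.$$
Then $v_l$ converges a.e. to a map $v$, equal to $g$ outside $\Omega$, and $E_s(v_l)^\frac12\le E_s(v_0)^\frac12+1$. Thus $E_s(v)<\infty$ and $Jv=Jv_0+\sum_lJw_l$. In particular $\langle Jv,\omega_m\rangle\ge\frac12$ for every $m$. The sum is locally finite in $\Omega\setminus K$, and we conclude that
\begin{equation}\label{suppJ}
K\subset\supp Jv\subset K\cup\bigcup_{l\ge0}N_l.
\end{equation}

By the continuity of $J$, there is a minimizer $u$ of $E_s$ among the maps into $\sph^1$ which equal $g$ outside $\Omega$ and satisfy $Ju=Jv$. By \eqref{J}, the maps $ue^{it\psi}$ are competitors for every $\psi\in H^s\cap L^\infty$ with compact support in $\Omega$, so $u$ is weakly $s$-harmonic (see the Appendix). If the essential range of $u$ on a ball is not $\sph^1$, then $u$ has a lifting in $H^\frac12$ there, and $Ju$ vanishes in that ball. By \eqref{suppJ} such a ball does not meet $K$. Finally, the last identity in \eqref{J} shows that $u$ is stationary in $\Omega\setminus\supp Jv$. The bound on $\sing(u)\setminus K$ now follows from \eqref{suppJ} and from Theorem \ref{thmreg}, applied to $u$ and to $v_0$.\hfill$\square$

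\appendix

\section{Appendix}

\subsection{The Poisson extension and the weak equation}

We denote by $E(u,v)$ the real bilinear form associated with $E$. For the following facts on the Poisson extension we refer to \cite[Sec. 2]{milsir}. If $h\in H^\frac12(\R^n,\mathbb{C})$ vanishes outside $\Omega$ and $W\in H^1(\R^{n+1}_+,\mathbb{C})$ has trace $h$, then
\begin{equation}\label{ext1}
E(h)=\int_{\R^{n+1}_+}|\nabla\tilde h|^2dX\le\int_{\R^{n+1}_+}|\nabla W|^2dX,\qquad\|\tilde h\|_{L^2(\R^{n+1}_+)}\le C(\Omega)\|h\|_{L^2}.
\end{equation}
The last inequality follows from $\|\tilde h\|_{L^2}^2=\int\frac{|\hat h(\xi)|^2}{2|\xi|}d\xi$, since $|\hat h|\le C\|h\|_{L^1}$ and $n\ge2$.

If $u\in\M{E}_g$ and $B_r(x)\Subset\Omega$, then $\tilde u\in H^1(B_r^+(x))$. For every $W\in H^1(\R^{n+1}_+,\mathbb{C})$ vanishing outside $B_r^+(x)$, with trace $h$, one has
\begin{equation}\label{ext2}
E(u,h)=\int_{B_r^+(x)}\nabla\tilde u\cdot\nabla W\,dX.
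\end{equation}
Combining this with \eqref{ext1}, we see that $V=\tilde u+W$ and its trace $v=u+h$ satisfy
\begin{equation}\label{ext3}
E(v)-E(u)\le\int_{B_r^+(x)}\left(|\nabla V|^2-|\nabla\tilde u|^2\right)dX.
\end{equation}

Let $\M{T}$ be the space of bounded functions in $H^\frac12(\R^n,\mathbb{C})$ with compact support in $\Omega$. Since $\lambda_u\in L^1(\Omega)$, mollification shows that \eqref{EL} is equivalent to
\begin{equation}\label{EL2}
E(u,\zeta)=\int_\Omega\lambda_u\,u\cdot\zeta\,dx\quad\text{for every }\zeta\in\M{T}.
\end{equation}
For real $\eta\in\M{T}$, the constraint $|u|=1$ gives
$$\big(u(x)-u(\xi)\big)\cdot\big((\eta u)(x)-(\eta u)(\xi)\big)=\frac{\eta(x)+\eta(\xi)}2\,|u(x)-u(\xi)|^2,$$
so \eqref{EL2} always holds for $\zeta=\eta u$. Writing $\zeta=(u\cdot\zeta)u+i(u\wedge\zeta)u$, we conclude that \eqref{EL} is also equivalent to
\begin{equation}\label{EL3}
E(u,i\psi u)=0\quad\text{for every real }\psi\in\M{T}.
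\end{equation}
The same computation applies to $E_s$, with $H^s$ in place of $H^\frac12$.

\subsection{An extension lemma}

The following is a free boundary variant of the construction of Luckhaus \cite{Luck}, see also \cite{HL}. We write $\sph^2_+$ for the upper hemisphere.

\begin{lem}\label{l:ext}
Let $f\in H^1(\sph^2_+,\mathbb{C})$ map the equator into $\sph^1$, and let $P\in\sph^1$, $\tau\in(0,1)$. Then there is $V\in H^1(B_1^+,\mathbb{C})$ which equals $f$ on $\sph^2_+$, maps the base into $\sph^1$, and satisfies, with a universal constant $C$,
$$\int_{B_1^+}|\nabla V|^2dX\le C\tau A,\qquad A:=\int_{\sph^2_+}\left(|\nabla f|^2+\tau^{-2}|f-P|^2\right)d\M{H}^2.$$
\end{lem}

\begin{proof}
Changing $\tau$ by a bounded factor, we may assume that $\tau<\frac12$ and $2\pi/\tau\in\mathbb{N}$. We use as coordinates the longitude $a$, the latitude $b$ and the depth $t=1-|X|$. The function
$$V_0:=P+\left(1-\frac t\tau\right)_+\big(f(a,b)-P\big)$$
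has energy at most $C\tau A$. It satisfies the constraint on the base except where $0<t<\tau$, and we correct it near this annulus.

By Fubini's theorem we can choose $b_0\in(\frac\tau2,\tau)$ and longitudes $a_l=a_0+l\tau$ with the following properties. On the graph $\M{G}$ formed by the parallel $\{b=b_0\}$ and the arcs $\{a=a_l,\ 0\le b\le b_0\}$, the trace of $f$ is continuous, $P_l:=f(a_l,0)\in\sph^1$, and
$$\tau\int_{\M{G}}\left(|f'|^2+\tau^{-2}|f-P|^2\right)d\M{H}^1\le CA.$$
The one-dimensional Sobolev inequality then gives $\sum_l|P_l-P|^2\le CA$. Let $q_l(t)$, $0\le t\le\tau$, be the difference between a shortest arc of $\sph^1$ from $P_l$ to $P$ and the chord from $P_l$ to $P$, both traversed with constant speed. Then $q_l(0)=q_l(\tau)=0$ and $|q_l|+\tau|q_l'|\le C|P_l-P|$.

Consider the boxes
$$Q_l:=\{a_l<a<a_{l+1},\ 0<b<b_0,\ 0<t<\tau\}.$$
Outside them, and on their faces $\{t=0\}$, $\{t=\tau\}$ and $\{b=b_0\}$, we set $V:=V_0$. On the faces $\{a=a_l\}$ we set $V:=V_0+(1-b/b_0)\,q_l(t)$. In this way $V$ is an $H^1$-function on the union of five faces of each box, and it maps the four edges of the remaining face $\{b=0\}$ into $\sph^1$. The sum of its Dirichlet integrals over all these faces is at most $CA$. We extend $V$ to $Q_l$ so that, in the coordinates $(a,b,t)$, it is constant along the rays issuing from the center of the face $\{b=0\}$. This face is then mapped into $\sph^1$. Since $Q_l$ is $3$-dimensional, the energy in $Q_l$ is at most $C\tau$ times the energy on the five faces, and the lemma follows.
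\end{proof}

\end{document}
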